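\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\vect}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Condensation of associating Lennard-Jones gases]{First-order condensation\\ of weakly associating Lennard-Jones gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
We consider atoms in $\R^d$, $d\geq2$, with a Lennard-Jones-type pair potential, for example the full 12--6 potential in three dimensions. The atoms may be joined into dimers or chains by flexible bonds of large but finite length. No other force acts between different molecules. We prove that such gases have a first-order phase transition (a) at low temperature, for dimers of arbitrarily small binding energy, and (b) at every temperature at which the second virial coefficient is negative, for long chains with a trace of monomers. In both cases countably many values of the association constant are excluded. In (a), the density of the saturated vapour has, up to an arbitrarily small error, the exponent predicted by the ideal mixture of clusters. We assume nothing about ground states, the shape of clusters, or the structure of the condensed phase.
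\end{quote}

\bigskip\noindent
{\it MSC 2020.} Primary \texttt{82B26}; Secondary \texttt{82B21, 82D60, 60K35}.

\medskip\noindent
{\it Keywords and phrases.} Classical particle system, Lennard-Jones potential, first-order phase transition, association equilibrium, Peierls estimate.

\section{Introduction and main results}

\noindent According to the droplet picture of Frenkel and Band, a cold and dilute gas consists of nearly independent clusters, and it condenses when the finite clusters can hold no more mass. Jansen and K\"onig \cite{JK} showed, under hypotheses on the shape and the surface free energy of clusters, that this picture approximates the free energy of a Lennard-Jones-type gas with exponentially small errors. Their ideal mixture condenses at a density of about $\e^{-\beta\nu^*}$, where $\nu^*$ is computed from ground state energies. No error bound of this kind shows that the real gas has a singularity. Moreover, for the three-dimensional Lennard-Jones potential the hypotheses are open, even at zero temperature.

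In this article we prove a true first-order transition, without these hypotheses. The price is that the atoms are allowed to associate through long bonds. The interaction of the atoms is kept in full, the model is invariant under Euclidean motions, and no mean-field limit is taken. The bonds may be arbitrarily weak. The instability comes from the Lennard-Jones attraction, and the role of the bonds is to provide a surface tension that we can bound from below.

\subsection{The model}

\noindent Let $d\geq2$. The energy of $N$ atoms is $U(\vect x)=\sum_{i<j}v(|x_i-x_j|)$.

\medskip
\noindent\textbf{Assumption (V).} {\it The function $v\colon(0,\infty)\to\R$ is continuous, and there are $s>d$, $\alpha>d+1$ and $C>0$ such that
\begin{itemize}
\item[(1)] $C^{-1}r^{-s}\leq v(r)\leq Cr^{-s}$ for all small $r$;
\item[(2)] $-Cr^{-\alpha}\leq v(r)\leq0$ for all $r\geq1$, and $v(r)<0$ for some $r\geq1$.
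\end{itemize}}
\medskip

We assume (V) throughout. The main example is $v(r)=4(r^{-12}-r^{-6})$ in $d=2$ or $3$. Its truncated and shifted versions are covered too, after a change of the unit of length. The free energy of the monatomic gas,
\[
f(\beta,\rho):=-\lim_{N/|\Lambda|\to\rho}\frac1{\beta|\Lambda|}\log\Big(\frac1{N!}\int_{\Lambda^N}\e^{-\beta U}\dd\vect x\Big),
\]
exists along growing cubes. It is finite, continuous and convex in $\rho\in[0,\infty)$, and the convergence is locally uniform \cite[Section 3.3]{R69}.

A \emph{molecule} of length $j$ is a sequence of $j$ atoms in which consecutive atoms are bonded. A bond from $x$ to $x'$ has weight $\ell^{-d}w((x'-x)/\ell)$. Here $\ell$ is the maximal bond length, and $w$ is a continuous radial probability density, supported in the unit ball, with $w(0)>0$. An example is the FENE spring of bead--spring models \cite{KG}, for which $w$ is a multiple of a power of $(1-|x|^2)_+$.

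Fix \emph{association constants} $\vect K=(K_1,\dots,K_n)\in[0,\infty)^n$, with $K_j>0$ for some $j\geq2$. The partition function at chemical potential $\mu$ is
\begin{equation}\label{Xi}
\Xi_\Lambda:=\sum_{M_1,\dots,M_n\geq0}\ \prod_{j=1}^n\frac{(K_j\e^{\beta\mu j})^{M_j}}{M_j!}\int\e^{-\beta U(\vect x)}\prod_{\text{bonds }(x,x')}\ell^{-d}w\Big(\frac{x'-x}\ell\Big)\,\dd\vect x .
\end{equation}
The integral runs over the positions in $\Lambda$ of the atoms of $M_j$ molecules of length $j$, for $j=1,\dots,n$. All pairs of atoms contribute to $U$. The pressure
\[
p_\ell(\mu):=\lim_{|\Lambda|\to\infty}\frac1{\beta|\Lambda|}\log\Xi_\Lambda
\]
exists and is the same for cubes and for tori, see Appendix~\ref{app}. It is convex in $\mu$. Its left and right derivatives $\rho^-_\ell(\mu)\leq\rho_\ell^+(\mu)$ are densities of atoms. There is a \emph{first-order transition} at $\mu$ if they differ. Equivalently, the free energy, defined as the Legendre transform of $p_\ell$, is affine on a non-trivial interval $[\rho^-_\ell(\mu),\rho_\ell^+(\mu)]$.

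\subsection{The ideal-bond model}

\noindent We compare \eqref{Xi} with a model in which the bonds act only through their entropy. Put $P(\phi):=\sum_jK_j\phi^j$, and let $\phi(\rho)\geq0$ solve $\phi P'(\phi)=\rho$. An ideal mixture of molecules in chemical equilibrium has free energy $I(\rho)/\beta$, where
\[
I(\rho):=\rho\log\phi(\rho)-P(\phi(\rho))=\sup_{\phi>0}\big(\rho\log\phi-P(\phi)\big).
\]
We substitute this for the ideal-gas part of $f$ and define
\begin{equation}\label{Phi}
\Phi(\rho):=f(\beta,\rho)+\frac1\beta\Big(I(\rho)-\rho(\log\rho-1)\Big).
\end{equation}
This is Wertheim's free energy for associating fluids \cite{W}, with the pair correlation at bond distance set to one. For chains it is a continuum form of the Flory--Huggins free energy \cite{F}.

Let $\M(\mu)$ be the set of minimisers of $\rho\mapsto\Phi(\rho)-\mu\rho$. By \eqref{super} and \eqref{Qbound} below, $\Phi(\rho)/\rho$ tends to $-\infty$ as $\rho\to0$ and to $+\infty$ as $\rho\to\infty$. Hence $\M(\mu)$ is a non-empty compact subset of $(0,\infty)$. If $\Phi$ is not convex, then some $\M(\mu)$ has more than one element.

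\subsection{Our results}

\noindent The first theorem says that the Maxwell construction for $\Phi$ is realised by a true transition at finite bond length. It holds at all temperatures and densities. The coexisting phases may be fluid, crystalline or neither.

\begin{theorem}[Coexistence at finite bond length]\label{thm:main}
Fix $\beta$, $\vect K$ and $\mu_0$, and suppose that $\M(\mu_0)$ is finite and has at least two elements. Then for every $\eta>0$ and all sufficiently large $\ell$ there are $\mu_\ell\in\R$ and $\sigma_-<\sigma_+$ in $\M(\mu_0)$ such that
\[
|\mu_\ell-\mu_0|\leq\eta,\qquad|\rho_\ell^-(\mu_\ell)-\sigma_-|\leq\eta,\qquad|\rho_\ell^+(\mu_\ell)-\sigma_+|\leq\eta .
\]
In particular, there is a first-order transition for all sufficiently large $\ell$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Its hypothesis can be verified although $f$ is not known. Let $E_k$ be the infimum of $U$ over configurations of $k$ atoms, and put
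\[
e_\infty:=\inf_k\frac{E_k}k=\lim_{k\to\infty}\frac{E_k}k,\qquad\nu^*:=\inf_k(E_k-ke_\infty),\qquad\nu_\eps:=\inf_k\Big(E_k-ke_\infty+\frac{k\eps}2\Big).
\]
Then $\nu^*>0$, see Section~\ref{sec:prep}, and $\nu_\eps\downarrow\nu^*$ as $\eps\downarrow0$. In the next theorem each atom has at most one partner, and $\eps$ is the binding energy of a pair.

\begin{theorem}[Condensation under arbitrarily weak association]\label{thm:weak}
For all $\eps\in(0,\nu^*)$ and $\delta>0$ there is $\beta_0$ with the following property. Let $\beta\geq\beta_0$. For all but countably many $K\in[\e^{\beta\eps},2\e^{\beta\eps}]$, and all sufficiently large $\ell$, the gas with $\vect K=(1,K)$ has a first-order transition at some $\mu_\ell$ with
\[
\Big|\mu_\ell-e_\infty+\frac\eps2\Big|\leq\delta,\qquad\e^{-\beta(\nu_\eps+\delta)}\leq\rho_\ell^-(\mu_\ell)\leq\e^{-\beta(\nu_\eps-\delta)},\qquad\rho_\ell^+(\mu_\ell)\geq\e^{-\beta\delta}.
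\]
\end{theorem}

Our last theorem concerns strongly bound molecules, and is not confined to low temperatures. Let $B_2(\beta):=\frac12\int_{\R^d}(1-\e^{-\beta v(|x|)})\,\dd x$ be the second virial coefficient. For the 12--6 potential it is negative at all temperatures below the Boyle temperature.

\begin{theorem}[Dimers and chains]\label{thm:chain}
Let $n\geq2$ and $\vect K=(K_1,0,\dots,0,1)$. Suppose that
\begin{itemize}
\item[(a)] $\beta$ is sufficiently large, depending only on $v$ and $d$; or
\item[(b)] $B_2(\beta)<0$ and $n$ is sufficiently large, depending also on $\beta$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item For all sufficiently small $K_1>0$ outside a countable set, there is a first-order transition for all sufficiently large $\ell$.
\item The same is true for $K_1=0$, unless the monatomic gas itself has a phase transition at this temperature, in the sense that $f(\beta,\cdot)$ is not real analytic on $(0,\infty)$.
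\end{enumerate}
\end{theorem}

Theorems~\ref{thm:weak} and~\ref{thm:chain} are proved in Section~\ref{sec:appl}.

\subsection{Discussion}

The exponent $\nu^*$ appeared in \cite{CKMS,JKM} as the location of a kink in a joint limit of zero temperature and zero density. At fixed temperature, the estimates of \cite{JK} and \cite{J} allow both a sharp transition and a fast cross-over, and \cite{J} conjectures that a low-density transition, if there is one, begins at density $\e^{-\beta\nu^*+o(\beta)}$. Theorem~\ref{thm:weak} produces a sharp transition with an exponent arbitrarily close to this one, for every potential satisfying (V). The perturbation is small in the following sense: at bounded densities, $\Phi$ and $f$ differ by at most $\eps/2+O(1/\beta)$ per atom, see \eqref{Fbeta}.

Few phase transitions have been proved in the continuum. The classical examples use a symmetry between species \cite{R71,GH}, a mean-field limit \cite{LP}, or very slow decay in one dimension \cite{Jo}. Lebowitz, Mazel and Presutti \cite{LMP} treated a Kac attraction of finite range, stabilised by a four-body repulsion; see \cite{PT} for the addition of a hard core. He, Jauslin, Lebowitz and Peled \cite{HJLP} admit general short-range potentials, but let them act only inside the boxes of a fixed grid, which makes the model reflection positive. Dereudre and Renaud-Chan \cite{DR} treat saturated interactions. The preprints \cite{O1,O2} construct special radial pair potentials in $\R^3$ whose free energy is singular in the temperature. As far as we know, no first-order transition without a symmetry between the phases has been published for a translation-invariant gas in $\R^3$ whose only intermolecular force is the 12--6 potential.

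We do not settle the problem for the monatomic Lennard-Jones gas. The bond length must be large, depending on $\beta$ and $\vect K$, and we give no numerical bound for it. The countable exceptional sets serve only to control the number of minimisers of $\Phi(\rho)-\mu\rho$.

The difficulty in Theorem~\ref{thm:main} is that nothing is known about the dense phase. Pirogov--Sinai theory \cite{PS}, as used in \cite{LMP}, needs expansions or decay of correlations in both phases, in order to compare partition functions up to boundary terms. We replace this step by a variational argument. Given a state that contains an interface, we cover space with independent random translates of the region occupied by one phase, as in Matheron's dead leaves model \cite{Ma}, and repair the seams. The entropy of the pieces is controlled by the chain rule, as in the proof of Shearer's inequality \cite{CGFS}. The new state cannot do better than equilibrium, so neither can the region we started from, up to the cost of the seams. Seams within one phase are much cheaper than interfaces, and a Peierls estimate follows.

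\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\noindent We absorb $\beta$ into $v$ and $\mu$, so that $\beta=1$. Write $\M:=\M(\mu_0)$ and
\[
g(\rho):=f(1,\rho)-\rho(\log\rho-1),\qquad W(\rho):=g(\rho)+I(\rho)-\mu_0\rho+p_0,
\]
with $p_0$ chosen so that $\min W=0$. We call the elements of $\M=\{W=0\}$ \emph{colours}.

The constants $C,C_0,c_0,c_1,c_2>0$ depend only on $d,v,w,\vect K,\mu_0$. The proof uses small parameters $\theta,\delta,\zeta$ and large integers $R,M$. They are chosen in the order
\[
\theta,\quad\delta,\quad R,\quad\zeta,\quad M,\quad\ell .
\]
We take $\mu=\mu_0+\lambda$ with $|\lambda|\leq\zeta$. The symbol $o(1)$ denotes an error that vanishes as first $\ell\to\infty$ and then $M\to\infty$, uniformly in the volume, in $\lambda$ and in the configuration. In particular we may assume that these errors are smaller than $\zeta$.

\subsection{Coarse graining}

We work on the torus $\T$ of side $LRn\ell$, with $L\in\N$ large, and measure distances between atoms on the torus. Let $\PP$ be the Gibbs measure. We use four nested partitions of $\T$ into cubes:
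\begin{itemize}
\item \emph{blocks} $b$ of side $Rn\ell$;
\item \emph{tiles} $i$ of side $n\ell$ and volume $V:=(n\ell)^d$;
\item \emph{cells} $c$ of side $\ell/M$ and volume $|c|$;
\item \emph{small cubes} $u$ of equal side between $1/2$ and $1$.
\end{itemize}
Distances between tiles, or between blocks, are sup-distances in their own lattice. \emph{Adjacent} means at distance one. For a set of tiles or blocks, $|\cdot|$ is the cardinality. For a set $T$ of tiles, $\partial T$ consists of the tiles of $T$ that are adjacent to a tile outside $T$.

Let $N_u$ and $N_c$ be the numbers of atoms in $u$ and $c$, and let $\rho_c:=N_c/|c|$ and $\kappa:=1+s/d>2$. The negative part of the interaction between an atom in $u$ and one in $u'$ is at most $J_{uu'}:=C(1+\dist(u,u'))^{-\alpha}$. For any configuration of $N$ atoms,
\begin{equation}\label{super}
U\geq c_0\sum_uN_u^\kappa-CN .
\end{equation}
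Indeed, if $N_u\geq2$, subdividing $u$ into at most $N_u/2$ equal cubes shows that at least $N_u/2$ pairs are within distance $CN_u^{-1/d}$. So the repulsion is at least a constant times $\sum_uN_u^\kappa-N$, while the remainder of $U$ is at least $-C\sum_uN_u^2$.

Let $Q_c(N):=|c|^{-N}\int_{c^N}\e^{-U}$. Define $Q_c^\circ(N)$ in the same way, but integrate only over positions at distance more than $1$ from the boundary of $c$. With $\rho=N/|c|$,
\begin{equation}\label{Qbound}
-\log Q_c^\circ(N)\leq C|c|(\rho+\rho^\kappa).
\end{equation}
To see this, divide the available cube into $\lceil N^{1/d}\rceil^d$ subcubes and place the atoms in the middle halves of distinct subcubes. Both $-|c|^{-1}\log Q_c(N)$ and $-|c|^{-1}\log Q_c^\circ(N)$ equal $g(\rho)+o(1)$, uniformly for bounded $\rho$. From \eqref{super} and \eqref{Qbound} we obtain
\begin{equation}\label{Wbound}
C^{-1}\rho^\kappa-C\leq W(\rho)\leq C(1+\rho^\kappa),\qquad W(\rho)-g(\rho)\geq-C .
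\end{equation}

The \emph{type} of a molecule is the sequence $t=(t_1,\dots,t_j)$ of the cells that contain its atoms; we write $j=j(t)$. Put
\[
\hat w(c,c'):=\frac1{ZM^d}\sup_{x\in c,\,x'\in c'}w\Big(\frac{x'-x}\ell\Big),\qquad q_t:=K_j|c|\prod_{a=1}^{j-1}\hat w(t_a,t_{a+1}),
\]
where $Z=1+o(1)$ makes $\hat w$ doubly stochastic. Then
\begin{equation}\label{marg}
\sum_{t\colon j(t)=j,\ t_a=c}q_t=K_j|c|\qquad\text{for all $a\leq j$ and all $c$}.
\end{equation}
We consider only types with $q_t>0$. Any two cells of such a type lie in equal or adjacent tiles, and the number of types meeting a given tile does not depend on $\ell$.

On molecules of type $t$, the a priori measure in \eqref{Xi}, including $K_j$ and the bond weights, is $q_tr_t$ times the uniform distribution. The function $r_t$ is at most $Z^{j-1}$. Since $w$ is uniformly continuous, we can divide the types into \emph{regular} and \emph{irregular} ones, in a translation-invariant way, so that $r_t\geq1-o(1)$ for regular types, and irregular types contribute only $o(1)|c|$ to \eqref{marg}.

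A configuration is now a pair $(m,y)$. Here $m_t$ is the number of molecules of type $t$, and $y_c\in c^{N_c}$ lists the positions of the atoms in $c$, ordered by type, number of the molecule, and place in the molecule. Take counting measure for $m$ and, given $m$, the uniform distribution for $y$. Then $\PP$ has density $\e^{-H}/\Xi_\T$, where
\[
H=\sum_t\Big(m_t\log\frac{m_t}{q_t}-m_t+\mathsf R_t\Big)-\mu\sum_cN_c+U,\qquad\mathsf R_t:=\log\frac{m_t!}{(m_t/\e)^{m_t}}-\sum\log r_t .
\]
The last sum is over the molecules of type $t$. We always have $\mathsf R_t\geq-o(1)m_t$, and for regular types $\mathsf R_t\leq1+\log(1+m_t)+o(1)m_t$.

Next we split $H$ into local terms. With $\phi_c:=\phi(\rho_c)$ and $0\log0=0$, put
\[
D_t:=m_t\log\frac{m_t}{q_t\prod_a\phi_{t_a}}-m_t+\frac{q_t}j\sum_{a=1}^j\phi_{t_a}^j .
\]
Minimising over $m_t$ gives $D_t\geq q_t\big(\frac1j\sum_a\phi_{t_a}^j-\prod_a\phi_{t_a}\big)\geq0$. For $j\geq2$, replace the first two of the numbers $\phi_{t_a}^j$ by their geometric mean before comparing arithmetic and geometric means. This gives
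\begin{equation}\label{AMGM}
D_t\geq\frac{q_t}j\big(\phi_{t_1}^{j/2}-\phi_{t_2}^{j/2}\big)^2 .
\end{equation}
By \eqref{marg}, $\sum_t(m_t\log(m_t/q_t)-m_t)=\sum_tD_t+\sum_c|c|I(\rho_c)$. Let $U_{cc'}$ be the interaction between two distinct cells, and set
\[
\tilde U_c:=U(y_c)-\frac12\sum_{u\subset c,\,u'\not\subset c}J_{uu'}N_u^2,\qquad\tilde U_{cc'}:=U_{cc'}+\sum_{u\subset c,\,u'\subset c'}J_{uu'}\frac{N_u^2+N_{u'}^2}2\geq0 .
\]
Then $H+p_0|\T|=\sum_ch_c$, where
\[
h_c:=|c|(W-g)(\rho_c)-\lambda N_c+\sum_{t\colon t_1=c}(D_t+\mathsf R_t)+\tilde U_c+\frac12\sum_{c'\neq c}\tilde U_{cc'} .
\]

Finally we split the entropy. For a law $\Q$ on configurations, let $\mathsf S(m)$ be the Shannon entropy of $m$. Let $\mathsf D(y\,|\,m)$ be the mean relative entropy of the conditional law of $y$ with respect to the uniform distribution. The free energy $\mathcal F(\Q):=\E_\Q H-\mathsf S(m)+\mathsf D(y\,|\,m)$ satisfies
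\begin{equation}\label{Gibbs}
\mathcal F(\Q)\geq-\log\Xi_\T,\qquad\mathcal F\big(\PP(\cdot\,|\,\mathcal A)\big)=-\log\Xi_\T-\log\PP(\mathcal A).
\end{equation}
By a \emph{state} we mean a law $\Q=\PP(\cdot\,|\,\mathcal A)$ with $\PP(\mathcal A)>0$, together with an ordering of the types and an ordering of the cells. For states all the terms below are finite, by \eqref{super}. The chain rule gives $\mathsf S(m)=\sum_t\mathsf s_t$ and $\mathsf D(y\,|\,m)=\sum_c\mathsf d_c$, with
\[
\mathsf s_t:=\mathsf S\big(m_t\,|\,(m_{t'})_{t'<t}\big),\qquad\mathsf d_c:=\mathsf D\big(y_c\,|\,m,(y_{c'})_{c'<c}\big).
\]
Dropping a conditioning increases $\mathsf S$ and decreases $\mathsf D$. So for every set $\mathcal T$ of types and every set $\mathcal C$ of cells,
\begin{equation}\label{chain}
\mathsf S(m_{\mathcal T})\geq\sum_{t\in\mathcal T}\mathsf s_t,\qquad\mathsf D(y_{\mathcal C}\,|\,m)\leq\sum_{c\in\mathcal C}\mathsf d_c .
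\end{equation}
Moreover $0\leq\mathsf s_t\leq1+\log(1+\E_\Q m_t)$, and therefore
\begin{equation}\label{ssmall}
\sum_{t\colon t_1=c}\mathsf s_t\leq o(1)\big(|c|+\E_\Q N_c\big).
\end{equation}
Define the local free energy of a tile, and its equilibrium mean, by
\[
\psi_i:=\frac1V\sum_{c\subset i}\Big(\E_\Q h_c+\mathsf d_c-\sum_{t\colon t_1=c}\mathsf s_t\Big),\qquad\bar\psi:=p_0-\frac{\log\Xi_\T}{|\T|}.
\]
Then \eqref{Gibbs} reads
\begin{equation}\label{logP}
-\frac1V\log\PP(\mathcal A)=\sum_i(\psi_i-\bar\psi).
\end{equation}

\subsection{Local estimates}

Put $S_c:=\sum_{u\subset c}N_u^\kappa$. The \emph{excess} of a cell is
\[
e_c:=|c|W(\rho_c)+\sum_{t\colon t_1=c}D_t+(S_c-C_0|c|)_+\geq0,
\]
with $C_0$ from the next lemma. Note that $N_c\leq S_c\leq C(|c|+e_c)$. For tiles we set
\[
e_i:=\frac1V\sum_{c\subset i}e_c,\qquad\tilde e_i:=\sum_{i'}(1+|i-i'|)^{1-\alpha}e_{i'} .
\]
The kernel is summable because $\alpha>d+1$.

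\begin{lemma}\label{lem:lower}
For suitable $C_0$ and $c_1$, every state satisfies $\psi_i\geq c_1\E_\Q e_i-C|\lambda|-o(1)$ for all tiles $i$.
\end{lemma}

\begin{proof}
Put
\[
G:=|c|(W-g)(\rho_c)+\tilde U_c-2c_1\big(|c|W(\rho_c)+(S_c-C_0|c|)_+\big).
\]
We claim that, for every value of $N_c$, the uniform average of $\e^{-G}$ over $y_c$ is at most $\e^{o(1)|c|}$. By \eqref{super}, $\tilde U_c\geq\frac12c_0S_c-C|c|$. By \eqref{Wbound} and Jensen's inequality, $|c|W(\rho_c)\leq C(|c|+S_c)$. So we can choose $c_1\leq1/2$ small and $C_0$ large such that $G\geq0$ whenever $S_c>C_0|c|$.

If $S_c\leq C_0|c|$, then $\rho_c\leq C_0$. The sum $\sum_{u'\not\subset c}J_{uu'}$ is bounded and tends to zero with the distance of $u$ from the boundary of $c$. H\"older's inequality therefore gives $\tilde U_c\geq U(y_c)-o(1)|c|$. This part of the average is at most $Q_c(N_c)\e^{|c|(g(\rho_c)+o(1))}=\e^{o(1)|c|}$, and the claim follows.

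The variational inequality for relative entropy, applied conditionally on $m$ and the earlier cells, now gives $\mathsf d_c+\E_\Q G\geq-o(1)|c|$. Also $h_c\geq G+2c_1e_c-(|\lambda|+o(1))N_c$. We conclude with \eqref{ssmall} and $N_c\leq C(|c|+e_c)$.
\end{proof}

Write $c\sim i$ if the cell $c$ lies in $i$ or in an adjacent tile.

\begin{lemma}\label{lem:rigid}
There is a non-decreasing function $\omega$ with $\omega(0+)=0$, independent of $M$ and $\ell$, such that for every configuration and tile $i$ there is a colour $\sigma$ with $\sum_{c\sim i}|c|\,|\rho_c-\sigma|\leq\omega(\tilde e_i)V$.
\end{lemma}

\begin{proof}
Rescale the union of the cells $c\sim i$ by $1/\ell$, to a cube $B$ of side $3n$. Regard $\rho$ as a step function on $B$. Fix $j\geq2$ with $K_j>0$ and put $\varphi:=\phi(\rho)^{j/2}$. By \eqref{AMGM} and the definition of $q_t$,
\[
\int_BW(\rho)+\int_B\int_Bw(x'-x)\big(\varphi(x)-\varphi(x')\big)^2\dd x\,\dd x'\leq C\tilde e_i .
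\]
Now $w$ is bounded below near $0$. Dividing each segment $[x,x']$ into a fixed number of equal pieces, we deduce $\int_B\int_B(\varphi(x)-\varphi(x'))^2\leq C\tilde e_i$.

Consider any sequence of such step functions with $\tilde e_i\to0$. Then $\varphi$ minus its mean tends to zero in measure, and so does $\dist(\rho,\M)$. Along a subsequence, $\rho$ therefore converges in measure to a constant $\sigma\in\M$. By \eqref{Wbound} it converges in $L^1(B)$.
\end{proof}

Fix $\delta_0\in(0,1]$ such that $2\omega(\delta_0)$ is less than the distance between any two colours. A tile with $\tilde e_i\leq\delta_0$ is given the colour from Lemma~\ref{lem:rigid}. This colour is unique, and adjacent coloured tiles have the same colour. For $\delta\leq\delta_0$, a tile is \emph{$\sigma$-pure} if it has colour $\sigma$ and $\tilde e_i\leq\delta$. The cost of a seam through $i$ will be measured by
\[
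X_i^\sigma:=\theta^2+\mathbf 1\{i\text{ is not $\sigma$-pure}\}+\tilde e_i .
\]

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
For every $\theta$, the following holds if $\delta$ and $\zeta$ are small enough. Let $\sigma$ be a colour, let $(T_l)$ be a partition of the set of tiles, and let $\Q^l$ be states with local free energies $\psi^l_i$. Then
\begin{equation}\label{glue}
\sum_l\Big(\sum_{i\in T_l}(\psi_i^l-\bar\psi)+C\sum_{i\in\partial T_l}\E_{\Q^l}X_i^\sigma\Big)\geq0 .
\end{equation}
Moreover,
\begin{equation}\label{psibar}
\bar\psi\leq-\lambda\sigma+o(1)\qquad\text{and}\qquad\sum_{c\subset i}|c|\,|\rho_c-\sigma|\leq CVX_i^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: expansion around $\sigma$.} Put $\phi_*:=\phi(\sigma)$ and $m_t^*:=q_t\phi_*^j$. By \eqref{marg}, the numbers $m_t^*$ would give every cell the density $\sigma$. Let
\[
D_t^*:=m_t\log\frac{m_t}{m_t^*}-m_t+m_t^*,\qquad\mathsf a(\rho):=(\log\phi_*-\mu)\rho-P(\phi_*)+p_0 .
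\]
Then $D_t^*\geq(\sqrt{m_t}-\sqrt{m_t^*})^2$, $\mathsf a(\sigma)+g(\sigma)=-\lambda\sigma$, and
\begin{equation}\label{raw}
H+p_0|\T|=\sum_t(D_t^*+\mathsf R_t)+\sum_c|c|\,\mathsf a(\rho_c)+U .
\end{equation}
We have $D_t-D_t^*=\sum_a\Delta_{t,a}$, where $\Delta_{t,a}:=m_t\log(\phi_*/\phi_{t_a})+\frac{q_t}j(\phi_{t_a}^j-\phi_*^j)$. Summing over the pairs $(t,a)$ with $t_a=c$, we find
\begin{equation}\label{flux}
\begin{aligned}
\sum\Delta_{t,a}&=|c|\,\mathsf a(\rho_c)-|c|(W-g)(\rho_c)+\lambda N_c,\\
\sum|\Delta_{t,a}|&\leq|c|\big(\rho_c|\log(\phi_c/\phi_*)|+|P(\phi_c)-P(\phi_*)|\big).
\end{aligned}
\end{equation}

\emph{Step 2: admissible errors.} Call a quantity attached to a tile $i$ \emph{admissible} if it has two properties. It is always at most $CV(1+\tilde e_i)$. On $\sigma$-pure tiles it is at most an arbitrarily small multiple of $V$, once $\delta$, $\zeta$ and $o(1)$ are small enough. We shall meet finitely many such quantities, so we may assume that each is at most $CVX_i^\sigma$.

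Let $\chi\geq0$ be continuous, with $\chi(\sigma)=0$ and $\chi(\rho)\leq C(1+\rho^\kappa)$. By \eqref{Wbound}, for every $\vartheta>0$,
\begin{equation}\label{chi}
\chi(\rho')\leq\vartheta+C_\vartheta|\rho'-\sigma|+CW(\rho)\qquad\text{whenever }0\leq\rho'\leq\rho+\sigma .
\end{equation}
Together with Lemma~\ref{lem:rigid}, this shows that $\sum_{c\sim i}|c|\chi(\rho_c)$ is admissible. This proves the second claim in \eqref{psibar}. Write $t\sim i$ if $t$ has a cell in $i$. Then
\begin{equation}\label{adm}
\sum_{t\sim i}\sum_a|\Delta_{t,a}|,\qquad\sum_{t\sim i}D_t^*,\qquad\sum_{t\sim i}|m_t-m_t^*|,\qquad\sum_{t\sim i\text{ irregular}}(m_t+m_t^*)
\end{equation}
are admissible. For the first sum use \eqref{flux}. The second follows from the first and the definition of $e_c$. The third follows from the second by the Cauchy--Schwarz inequality, and the fourth follows from the third.

\emph{Step 3: a trial law.} Put $T_l^\circ:=T_l\setminus\partial T_l$, and call $F:=\bigcup_l\partial T_l$ the \emph{seam}. A type that meets $T_l^\circ$ is contained in $T_l$. We say that it \emph{straddles} if it also meets $F$. Take independent samples $(m^l,y^l)$ from the $\Q^l$ and set
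\[
m'_t:=\begin{cases}m_t^l&\text{if $t$ is contained in $T_l^\circ$, or meets $T_l^\circ$ and is regular},\\ \lfloor m_t^*\rfloor&\text{if $t$ is contained in $F$ and is regular},\\0&\text{otherwise}.\end{cases}
\]
The surviving atoms in $T_l^\circ$ keep their positions from $y^l$. In each cell $c$ of the seam, we draw the positions of all $N_c'$ atoms afresh, from the Gibbs measure with partition function $Q_c^\circ(N'_c)$. Let $\Q'$ be the law of the result.

Interactions between different sets $T_l^\circ$, and between a seam cell and any other cell, act over distances at least $1$. They are non-positive and we drop them. The relative entropy $\mathsf D(y'\,|\,m')$ can only increase if we condition on all the $m^l$, and deleting atoms can only decrease it. Using \eqref{chain} and \eqref{raw}, we get
\begin{equation}\label{new}
\begin{aligned}
\mathcal F(\Q')+p_0|\T|\leq\E\Big[&\sum_t(D_t^{*\prime}+\mathsf R'_t)+\sum_c|c|\,\mathsf a(\rho'_c)+\sum_lU(y'_{T_l^\circ})-\sum_{c\subset F}\log Q_c^\circ(N'_c)\Big]\\
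&+\sum_l\Big(\sum_{c\subset T_l^\circ}\mathsf d_c^l-\sum_{t\subset T_l^\circ}\mathsf s_t^l\Big).
\end{aligned}
\end{equation}
Primes refer to the new configuration. On the other hand, by \eqref{flux} and $\tilde U_{cc'}\geq0$, the $l$-th sample satisfies
\begin{equation}\label{old}
\begin{aligned}
\sum_{c\subset T_l^\circ}h_c\geq&\sum_{t\colon t_1\subset T_l^\circ}(D_t^*+\mathsf R_t)+\sum_{c\subset T_l^\circ}|c|\,\mathsf a(\rho_c)+U(y_{T_l^\circ})\\
&-\sum_{t\subset T_l\text{ straddling}}\sum_a|\Delta_{t,a}|-\frac12\sum_{u\subset T_l^\circ,\,u'\not\subset T_l^\circ}J_{uu'}N_u^2 .
\end{aligned}
\end{equation}

\emph{Step 4: comparison of \eqref{new} and \eqref{old}.} Types contained in some $T_l^\circ$ contribute equally to both. Every other type meets the seam, and we charge it to a seam tile that it meets. We check that all remaining terms are bounded by admissible quantities. For $i\in\partial T_l$ these are evaluated in the $l$-th sample.

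(a) \emph{Types meeting the seam.} The term $D_t^{*\prime}$ equals $D_t^*$ for regular straddling types, is at most $1$ for regular types in $F$, and equals $m_t^*$ for irregular ones. The terms $\mathsf R'_t$ and $-\mathsf R_t$ add up to at most $o(1)V(1+\tilde e_i)$ per tile, because only regular types survive. By \eqref{ssmall}, the same bound holds in expectation for the entropies $\mathsf s_t^l$ that are missing in \eqref{new}. The terms $\Delta_{t,a}$ are covered by \eqref{adm}.

(b) \emph{Seam cells.} Here $\rho'_c\leq\rho_c+\sigma$, and $\sum_{c\subset i}|c|\,|\rho'_c-\sigma|\leq n\sum_{t\sim i}|m'_t-m_t^*|$ is admissible. By \eqref{Qbound} and the locally uniform convergence to $g$, there is a function $\chi$ as in Step 2 with
\[
\mathsf a(\rho'_c)-|c|^{-1}\log Q_c^\circ(N'_c)\leq\chi(\rho'_c)-\lambda\sigma+o(1).
\]
By \eqref{chi}, the contribution of the cells of $i$ is admissible.

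(c) \emph{Deleted atoms.} Let $N_u^-$ be the number of atoms in $u\subset T_l^\circ$ that belong to deleted molecules charged to $i$. The number $N^-:=\sum_uN_u^-$ is admissible by \eqref{adm}. The deletion changes the terms $|c|\,\mathsf a(\rho_c)$ by at most $CN^-$ in total. It raises the energy by at most
\[
\sum_{u,u'}J_{uu'}N_u^-N_{u'}\leq C\Big(\sum_u(N_u^-)^2\Big)^{1/2}\big(V(1+\tilde e_i)\big)^{1/2},
\]
by the Cauchy--Schwarz inequality. H\"older's inequality bounds $\sum_u(N_u^-)^2$ by $(N^-)^{\frac{\kappa-2}{\kappa-1}}(CV(1+\tilde e_i))^{\frac1{\kappa-1}}$. So this term is admissible.

(d) \emph{Attraction across the cut.} Consider the last sum in \eqref{old}. The cubes $u$ in a tile $i'\in T_l^\circ$ contribute at most
\[
o(1)V(1+e_{i'})\sum_{i''\notin T_l^\circ}|i'-i''|^{-\alpha}.
\]
For $i''$ adjacent to $i'$ this follows from H\"older's inequality, as in Lemma~\ref{lem:lower}. For the other $i''$, the factor $o(1)$ is $C\ell^{d-\alpha}$. The discretised segment from $i'$ to $i''$ contains a tile $i\in\partial T_l$. If $|i-i'|=r$, then at most $C(r'/r)^{d-1}$ tiles $i''$ at distance $r'\geq r$ from $i'$ have a segment through $i$. Hence
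\[
\sum_{i''\notin T_l^\circ}|i'-i''|^{-\alpha}\leq C\sum_{i\in\partial T_l}|i-i'|^{1-\alpha}.
\]
Summing over $i'$, the total is at most $o(1)V\sum_{i\in\partial T_l}(1+\tilde e_i)$.

Altogether,
\[
\frac1V\big(\mathcal F(\Q')+p_0|\T|\big)\leq\sum_l\Big(\sum_{i\in T_l^\circ}\psi_i^l+C\sum_{i\in\partial T_l}\E_{\Q^l}X_i^\sigma\Big).
\]
By \eqref{Gibbs}, the left side is at least $\sum_i\bar\psi$. By Lemma~\ref{lem:lower}, $\psi_i^l\geq-C\zeta\geq-\theta^2$, so we may replace $T_l^\circ$ by $T_l$. This proves \eqref{glue}.

For the first claim in \eqref{psibar}, carry out Step 3 with $F=\T$. Then $\rho'_c=\sigma+o(1)$ in every cell, and the right side of \eqref{new} is at most $|\T|(-\lambda\sigma+o(1))$.
\end{proof}

Combining Lemma~\ref{lem:lower} with \eqref{psibar}, we have in every state
\begin{equation}\label{basic}
\psi_i-\bar\psi\geq c_1\E_\Q e_i-C\zeta .
\end{equation}
The error $C\zeta$ is of volume order. The purpose of the next subsection is to remove it away from interfaces.

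\subsection{The cost of an interface}

For a set $\Gamma$ of blocks, let $e(\Gamma)$ be the sum of $e_i$ over its tiles. A ball $B$ in the lattice of blocks, possibly a single block, is \emph{heavy} if $e(B)>\theta R^{d-1}|B|$. A block is \emph{bad} if it lies in a heavy ball, and \emph{good} otherwise. We choose $R\geq\delta^{-1}\theta^{-2}$ and put
\[
\theta':=\theta^{d/(d-1)}.
\]
Thus $\theta^2\leq\theta'$, and $\theta'/\theta\to0$ as $\theta\to0$.

\begin{lemma}\label{lem:block}
If $\theta$ is small, every good block $b$ can be given a colour $\sigma$ so that adjacent good blocks have the same colour, and $\sum_{i\in b}X_i^\sigma\leq C\theta'R^d$.
\end{lemma}

\begin{proof}
No ball around $b$ is heavy. Summing over dyadic shells gives
\begin{equation}\label{maxi}
\sum_{b'}(1+|b-b'|)^{1-\alpha}e(b')\leq C\theta R^{d-1}.
\end{equation}
For arbitrary blocks $b,b'$ and tiles $i'\in b'$ we also have
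\begin{equation}\label{kernel}
\sum_{i\in b}(1+|i-i'|)^{1-\alpha}\leq C(1+|b-b'|)^{1-\alpha}.
\end{equation}
Hence the sum of $\tilde e_i$ over the cube $b^+$ formed by $b$ and its neighbours is at most $C\theta R^{d-1}$. In particular, $b^+$ contains at most $C\theta R^{d-1}$ uncoloured tiles.

Tiles of different colours are not adjacent. By the isoperimetric inequality in a discrete cube, each colour class in $b^+$, or else its complement, has at most $C(\theta R^{d-1})^{d/(d-1)}=C\theta'R^d$ tiles. For small $\theta$, exactly one colour $\sigma$ therefore occupies all but $C\theta'R^d$ tiles of $b^+$. We give this colour to $b$. Adjacent good blocks get the same colour, since their cubes share at least $R^d$ tiles. Finally, at most $C\theta R^{d-1}/\delta\leq C\theta'R^d$ tiles of $b$ have $\tilde e_i>\delta$.
\end{proof}

Let $\Gamma$ be a non-empty set of blocks. Let $\tau$ assign a colour to every block outside $\Gamma$, with equal colours on adjacent blocks. Put
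\[
A_\sigma^0:=\{b\colon\dist(b,\Gamma)\geq2,\ \tau(b)=\sigma\}.
\]
Let $\mathcal A(\Gamma,\tau)$ be the event that
\begin{itemize}
\item[(i)] $e(\Gamma)\geq3^{-d}\theta R^{d-1}|\Gamma|$;
\item[(ii)] every block $b$ at distance $1$, $2$ or $3$ from $\Gamma$ is good and has colour $\tau(b)$;
\item[(iii)] for each $\sigma$, all but at most $\theta^2|A_\sigma^0|$ blocks of $A_\sigma^0$ are good and have colour $\sigma$.
\end{itemize}

\begin{prop}[Peierls estimate]\label{prop:peierls}
If $\theta$ is small and $\zeta\leq\theta^2/R$, then
\[
\PP(\mathcal A(\Gamma,\tau))\leq\exp\big(-c_2\theta R^{d-1}V|\Gamma|\big).
\]
\end{prop}

\begin{proof}
We may assume that the event has positive probability. Let $\Q$ be $\PP$ conditioned on it, with arbitrary orderings. Fix $\sigma$ with $A_\sigma^0\neq\emptyset$ and write $x_i:=\E_\Q X_i^\sigma$.

\emph{Step 1: choice of the boundary.} Let $A=A_\sigma$ be the set of tiles obtained by shifting $A_\sigma^0$ by $\xi\in\{0,\dots,R-1\}^d$ tiles. For every $\xi$, the set $A$ lies in blocks with $\tau=\sigma$, and it covers all such blocks at distance at least $3$ from $\Gamma$. Its boundary lies in blocks covered by (ii), and $|\partial A|\leq CR^{d-1}|\Gamma|$. A given tile belongs to $\partial A$ for at most a fraction $2d/R$ of the shifts. By Lemma~\ref{lem:block} we can therefore fix $\xi$ so that
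\begin{equation}\label{bdry}
\sum_{i\in\partial A}x_i\leq C\theta'R^{d-1}|\Gamma| .
\end{equation}
We claim that
\begin{equation}\label{claim}
\sum_{i\in A}(\psi_i-\bar\psi)\geq-C\theta'R^{d-1}|\Gamma| .
\end{equation}
By \eqref{basic}, the left side is non-negative unless $\sum_{i\in A}\E_\Q e_i\leq C\zeta|A|$. So we assume this inequality.

\emph{Step 2: the mean cost of a seam inside $A$.} We show that
\begin{equation}\label{bulk}
\sum_{i\in A}x_i\leq C\theta'|A| .
\end{equation}
At most $2^d|A^0_\sigma|=2^dR^{-d}|A|$ blocks meet $A$. By (ii), (iii) and Lemma~\ref{lem:block}, it suffices to bound $\sum_{i\in A}\E_\Q\tilde e_i$. The terms $e_{i'}$ with $i'\in A$ contribute at most $C\zeta|A|$.

For the other terms, let $b$ meet $A$ and let $b_*$ be a good block nearest to $b$. If $b'$ is not contained in $A$, then every path from $b$ to $b'$ contains a block at distance $1$ or $2$ from $\Gamma$, and such a block is good. Hence $|b-b_*|\leq|b-b'|$, and so $|b_*-b'|\leq2|b-b'|$. By \eqref{kernel}, and \eqref{maxi} at $b_*$, the tiles $i'\notin A$ contribute at most $C\theta R^{d-1}\leq C\theta'R^d$ to $\sum_{i\in b}\tilde e_i$. This proves \eqref{bulk}.

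\emph{Step 3: dead leaves.} Let $\mathsf N$ be the number of tiles of $\T$. Let $z_1,z_2,\dots$ be independent uniform translations of the lattice of tiles, and put
\[
T_l:=(A+z_l)\setminus\bigcup_{k<l}(A+z_k).
\]
Almost surely these sets form a finite partition. Apply \eqref{glue}, with $\Q^l$ the translate of the state $\Q$ by $z_l$, and average over the $z_l$.

Let $\pi:=|A|/\mathsf N$. For $i\in A$, the probability that $i+z_l\in T_l$ is $(1-\pi)^{l-1}$. These probabilities sum to $1/\pi$. For $i\in A\setminus\partial A$, the event $i+z_l\in\partial T_l$ requires that one of the earlier translates is adjacent to $i+z_l$ without containing it, and that the other $l-2$ miss it. Its probability is at most $(l-1)(1-\pi)^{l-2}3^d|\partial A|/\mathsf N$, and these bounds sum to $\pi^{-1}3^d|\partial A|/|A|$. After multiplying by $\pi$ we obtain
\[
\sum_{i\in A}(\psi_i-\bar\psi)+C\sum_{i\in\partial A}x_i+C\frac{|\partial A|}{|A|}\sum_{i\in A}x_i\geq0 .
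\]
With \eqref{bdry} and \eqref{bulk}, this is \eqref{claim}.

\emph{Step 4: summation.} The sets $A_\sigma$ are disjoint. The tiles outside their union number at most $CR^d|\Gamma|$ and include all tiles of $\Gamma$. On them we use \eqref{basic} and (i). Then \eqref{logP} and \eqref{claim} give
\[
-\frac1V\log\PP(\mathcal A(\Gamma,\tau))\geq\big(3^{-d}c_1\theta-C\zeta R-C\theta'\big)R^{d-1}|\Gamma| .
\]
For small $\theta$ the bracket is at least $c_2\theta$.
\end{proof}

\subsection{Contours}

A \emph{contour} is a connected component of the set of blocks within distance $3$ of a bad block. We mark each of its blocks as bad or with its colour. A contour is \emph{large} if it has more than $L/10$ blocks, and \emph{small} otherwise.

A small contour $\gamma$ lifts to $\mathbb Z^d$. Its \emph{hull} is the set of blocks that cannot be joined to infinity by a nearest-neighbour path avoiding $\gamma$. The hull has at most $|\gamma|^d$ blocks. The blocks outside the hull and adjacent to it are adjacent to $\gamma$, and they form a connected set \cite{T}. They belong to no contour, so they are good and have a common colour, the \emph{outer colour} of $\gamma$. It follows that a contour meeting a hull is contained in it, and that two hulls are either nested or at distance at least two.

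\begin{lemma}\label{lem:contour}
Fix a block $b_0$. The probability that there is a large contour, or a small contour whose hull contains $b_0$, is $o(1)$, uniformly in $L$.
\end{lemma}

\begin{proof}
On this event we select a family of contours in several rounds. First we select all large contours, and all small contours whose hull contains $b_0$. At every stage, no selected contour will lie in the hull of an unselected one.

Given the selected family, let $\Gamma$ be the set of its bad blocks. Call an unselected contour \emph{outermost} if it does not lie in the hull of another unselected contour. On the hull of an outermost contour, let $\tau$ be its outer colour. All other blocks outside $\Gamma$ are good, and there we let $\tau$ be their own colour. Then $\tau$ agrees on adjacent blocks. Every component of the complement of $\Gamma$ contains a good block of a selected contour. Hence $(\Gamma,\tau)$ is determined by the selected contours and their marks.

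Condition (ii) holds by construction. The set $\Gamma$ is a union of heavy balls. By Vitali's covering lemma it contains disjoint heavy balls of total size at least $3^{-d}|\Gamma|$, so (i) holds too.

Suppose that (iii) fails for some $\sigma$. Then the hulls of outermost contours in $A^0_\sigma$ cover more than $\theta^2|A_\sigma^0|$ blocks. Let $N_k$ be the number of these contours with $2^k\leq|\gamma|<2^{k+1}$. For some $k\geq1$ we have
\[
N_k2^{(k+1)d}\geq2^{-k}\theta^2|A_\sigma^0| .
\]
We select these $N_k$ contours and repeat. The procedure terminates, and at the end the configuration belongs to $\mathcal A(\Gamma,\tau)$.

It remains to count the possible outcomes. There are at most $C^j$ marked connected sets of $j$ blocks through a given block. A contour $\gamma$ of the first round contains a block within distance $10|\gamma|$ of $b_0$. So the first round has at most $C^j$ outcomes of total size $j$.

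Now fix the outcomes of the earlier rounds, and consider a later round of total size $j$. There are at most $|\M|j^2$ choices for $(\sigma,k,N_k)$. The number of ways to choose one block of each new contour is at most
\[
\binom{|A_\sigma^0|}{N_k}\leq\big(\e\,\theta^{-2}2^{(k+1)d+k}\big)^{N_k}\leq C_\theta^j,
\]
because $2^kN_k\leq j$. The shapes and marks contribute another factor $C^j$. Summing over the ways of dividing the total size among the rounds, we find at most $C_\theta^j$ complete outcomes of total size $j$, with a larger $C_\theta$.

Since $|\Gamma|\geq7^{-d}j$, Proposition~\ref{prop:peierls} bounds the probability in question by
\[
\sum_{j\geq1}C_\theta^j\exp\big(-7^{-d}c_2\theta R^{d-1}Vj\big).
\]
This tends to zero as $\ell\to\infty$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bar\rho$ be the number of atoms divided by $|\T|$. By \eqref{logP} and \eqref{basic} for $\Q=\PP$, the average of $\E e_i$ over all tiles is at most $C\zeta$. If there is no large contour, then all blocks outside the hulls are good and have one common colour. This follows from the construction of $\tau$ above, with no contour selected. By Lemma~\ref{lem:contour}, the probability of a large contour and the expected fraction of blocks in hulls are both $o(1)$. Using \eqref{psibar}, Lemma~\ref{lem:block} and $X_i^\sigma\leq2+\tilde e_i$, we obtain
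\begin{equation}\label{bimodal}
\E\dist(\bar\rho,\M)\leq C\theta'
\end{equation}
for all $|\lambda|\leq\zeta$ and all large $L$.

If $p_\ell$ is differentiable at $\mu$, then $\bar\rho\to p_\ell'(\mu)$ in probability as $L\to\infty$, by the exponential Chebyshev inequality. So \eqref{bimodal} gives $\dist(p'_\ell(\mu),\M)\leq C\theta'$ at every point of differentiability in $[\mu_0-\zeta,\mu_0+\zeta]$.

By \eqref{psibar}, $p_\ell(\mu_0+\lambda)\geq p_0+\lambda\sigma-o(1)$ for every colour $\sigma$. By Lemma~\ref{lem:lower} with $\lambda=0$ and $\Q=\PP$, $p_\ell(\mu_0)\leq p_0+o(1)$. Convexity now shows that $p'_\ell\geq\max\M-o(1)$ to the right of $\mu_0+\zeta/2$, and $p'_\ell\leq\min\M+o(1)$ to the left of $\mu_0-\zeta/2$.

Choose $\theta$ so small that $\zeta\leq\eta$, $C\theta'\leq\eta$, and the closed $C\theta'$-neighbourhoods of the colours are disjoint. The monotone function $p'_\ell$ takes its values in these neighbourhoods and visits at least two of them. Hence it jumps from one to another at some $\mu_\ell\in(\mu_0-\zeta,\mu_0+\zeta)$.
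\end{proof}

\section{Proof of Theorems~\ref{thm:weak} and~\ref{thm:chain}}\label{sec:appl}

\noindent We restore $\beta$ to the notation. To apply Theorem~\ref{thm:main}, we need to know that $\Phi$ is not convex and that the sets $\M(\mu)$ are finite.

\subsection{Preparations}\label{sec:prep}

The first lemma is a form of the Gibbs phase rule.

\begin{lemma}\label{lem:rule}
Suppose that exactly two entries of $\vect K$ are positive. Fix $\beta$ and one of these entries. For all but countably many values of the other entry $K_j$, every set $\M(\mu)$ has at most two elements.
\end{lemma}

\begin{proof}
Put $z:=\log K_j$. The function $P(\phi)-\rho\log\phi$ is jointly convex in $(z,\log\phi)$. So its minimum $-I(\rho)$ is convex in $z$, with derivative $K_j\phi(\rho)^j$. Therefore $\Pi(\mu,z):=\max_\rho(\mu\rho-\Phi(\rho))$ is convex on $\R^2$, and its subdifferential at $(\mu,z)$ contains the point $(\rho,\beta^{-1}K_j\phi(\rho)^j)$ for every $\rho\in\M(\mu)$.

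A non-trivial affine relation between these two coordinates is a non-zero polynomial equation in $\phi$ with at most three terms. By Descartes' rule it has at most two positive roots. So three minimisers give a subdifferential with non-empty interior. Subdifferentials at different points have disjoint interiors, hence this happens for only countably many $(\mu,z)$.
\end{proof}

We next check that $\nu^*>0$. Let $r\geq1$ with $v(r)<0$. Given $k$ atoms, add their mirror image in a hyperplane that has all of them on one side, the nearest at distance $r/2$. All new interactions are non-positive, and one equals $v(r)$. Thus $2ke_\infty\leq E_{2k}\leq2E_k+v(r)$, and $\nu^*\geq|v(r)|/2$.

The function
\[
\mathfrak m(\nu):=\inf_k\frac{E_k-\nu}k,\qquad\nu>0,
\]
is concave and continuous. It equals $e_\infty$ on $(0,\nu^*]$, decreases strictly on $[\nu^*,\infty)$, and satisfies $\mathfrak m(\nu_\eps)=e_\infty-\eps/2$. For potentials of finite range, the next lemma goes back to \cite{CKMS,JKM}. We include a proof that allows for the tail and needs no hypothesis on ground states.

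\begin{lemma}\label{lem:saha}
Let $\rho=\e^{-\beta\nu}$. Then $f(\beta,\rho)/\rho\to\mathfrak m(\nu)$ as $\beta\to\infty$, locally uniformly in $\nu\in(0,\infty)$.
\end{lemma}

\begin{proof}
For the upper bound, fix $k$ and $\eta>0$. Choose a bounded open set of configurations of $k$ atoms with energy at most $E_k+\eta$. A large cube $\Lambda$ contains $a|\Lambda|$ boxes at mutual distance at least $1$ that can each hold this set, where $a=a(k,\eta)>0$. Filling $N/k$ of the boxes shows that the canonical partition function is at least $\binom{a|\Lambda|}{N/k}(a'\e^{-\beta(E_k+\eta)})^{N/k}$, with $a'=a'(k,\eta)>0$. Hence $f(\beta,\rho)/\rho\leq(E_k+\eta-\nu)/k+O(1/\beta)$.

For the lower bound, let $U^r\geq U$ be the energy with all pairs at distance more than $r\geq1$ omitted. Given $\eta\in(0,1)$, \eqref{super} shows that $\eta U^r+(U-U^r)\geq-C\eta N$ if $r$ is large. Thus $U\geq(1-\eta)U^r-C\eta N$.

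Split a configuration into clusters by joining atoms at distance at most $r$. On a cluster of $k$ atoms, $(1-\eta)U^r\geq(1-\eta)E_k\geq E_k$. We drop the exclusion between clusters, and bound the volume of connected configurations by counting spanning trees. The pressure $p$ of the monatomic gas then satisfies
\[
\beta p(\mu)\leq\sum_{k\geq1}C_r^k\,\e^{-\beta(E_k-k\mu-C\eta k)}.
\]
For $\mu=\mathfrak m(\nu)-2C\eta$, the bracket in the exponent is at least $\nu+C\eta k$. So $\beta p(\mu)\leq\rho$ for large $\beta$, and $f(\beta,\rho)\geq\mu\rho-p(\mu)\geq(\mu-1/\beta)\rho$.

This proves pointwise convergence. It is locally uniform because $f(\beta,\rho)/\rho$ is monotone in $\rho$ and $\mathfrak m$ is continuous.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}

Here $\rho=\phi+2K\phi^2$, so $\phi(\rho)$ is within a constant factor of $\min\{\rho,\sqrt{\rho/K}\}$. For $\rho=\e^{-\beta\nu}$ it follows that
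\begin{equation}\label{Fbeta}
F_\beta(\nu):=\frac{\Phi(\rho)}\rho=\frac{f(\beta,\rho)}\rho-\frac12(\eps-\nu)_++O(1/\beta),
\end{equation}
uniformly in $\nu\in\R$ and $K\in[\e^{\beta\eps},2\e^{\beta\eps}]$. By Lemma~\ref{lem:saha}, $F_\beta$ converges locally uniformly on $(0,\infty)$ to
\[
F(\nu):=\mathfrak m(\nu)-\tfrac12(\eps-\nu)_+ .
\]
Put $\mu_*:=e_\infty-\eps/2$. Then $F(\nu)=\mu_*+\nu/2$ on $(0,\eps]$, $F>\mu_*$ on $(0,\nu_\eps)$, and $F<\mu_*$ on $(\nu_\eps,\infty)$. The bound $U\geq Ne_\infty$ gives, for all real $\nu$,
\begin{equation}\label{stab}
F_\beta(\nu)\geq e_\infty-\nu-\tfrac12(\eps-\nu)_+-O(1/\beta).
\end{equation}

It suffices to prove the theorem with $2\delta$ in place of $\delta$, and for $\delta<\eps/2$. Choose $\delta'\in(0,\delta)$ such that $F\geq\mu_*+2\delta'$ on $[\delta,\nu_\eps-\delta]$ and $F(\nu_\eps+\delta/2)\leq\mu_*-2\delta'$. Let $\beta$ be large and $|\mu-\mu_*|\leq\delta'$. The elements of $\M(\mu)$ correspond to the minimisers of
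\[
G_\mu(\nu):=\e^{-\beta\nu}\big(F_\beta(\nu)-\mu\big).
\]
This function is positive on $[\delta,\nu_\eps-\delta]$. At $\nu_\eps+\delta/2$ it is at most $-\frac12\delta'\e^{-\beta(\nu_\eps+\delta/2)}$. On $[\nu_\eps+\delta,\infty)$ it is at least $-C\e^{-\beta(\nu_\eps+\delta)}$, by \eqref{stab}. So every minimiser is either \emph{dense}, meaning $\nu\leq\delta$, or \emph{dilute}, meaning $|\nu-\nu_\eps|\leq\delta$.

For $\mu=\mu_*+\delta'$ we have $G_\mu(\delta')\leq-\frac14\delta'\e^{-\beta\delta'}$, so all minimisers are dense. For $\mu=\mu_*-\delta'$, the function $G_\mu$ is positive on $(-\infty,\delta']$ by \eqref{stab}, and on $[\delta',\delta]$ because $F>\mu_*$ there. So all minimisers are dilute.

The set of $\mu$ with a dense minimiser and the set of $\mu$ with a dilute minimiser are closed and non-empty, and they cover $[\mu_*-\delta',\mu_*+\delta']$. They therefore have a common point $\mu_0$. For $K$ outside the countable set of Lemma~\ref{lem:rule}, $\M(\mu_0)$ consists of exactly one dilute and one dense point. We conclude by Theorem~\ref{thm:main}, with $\eta$ small compared with $\e^{-\beta(\nu_\eps+\delta)}$. \qed

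\subsection{Proof of Theorem~\ref{thm:chain}}

First let $K_1=0$. Then $I(\rho)=\frac\rho n(\log\frac\rho n-1)$, and
\[
\frac{\Phi(\rho)}\rho=\frac{f(\beta,\rho)}\rho-\Big(1-\frac1n\Big)\frac{\log\rho}\beta+\text{const}.
\]
We look for $0<\rho_1<\rho_2$ such that
\begin{equation}\label{nonconvex}
\Phi(\rho_1)/\rho_1>\Phi(\rho_2)/\rho_2 .
\end{equation}
Since $\Phi(0)=0$, this implies that $\Phi$ is not convex.

In case (a), take $\rho_1=\e^{-2\beta\nu^*/3}$ and $\rho_2=\e^{-\beta\nu^*/3}$. By Lemma~\ref{lem:saha}, both values of $f/\rho$ tend to $e_\infty$. The logarithmic terms differ by at least $\nu^*/6$, for every $n\geq2$. So \eqref{nonconvex} holds for large $\beta$.

In case (b), the virial expansion \cite[Section 4.3]{R69} gives $\beta f(\beta,\rho)/\rho-\log\rho+1=B_2(\beta)\rho+O(\rho^2)$. Fix small $\rho_1<\rho_2$ such that this expression is larger at $\rho_1$ than at $\rho_2$. The remaining term $n^{-1}\log\rho$ in $\beta\Phi(\rho)/\rho$ does not spoil the inequality if $n$ is large.

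The strict inequality \eqref{nonconvex} persists for small $K_1>0$. Part (1) now follows from Lemma~\ref{lem:rule} and Theorem~\ref{thm:main}.

For part (2), suppose that $f(\beta,\cdot)$ is real analytic on $(0,\infty)$. Then so is $\Phi$. Since $\Phi$ is not affine, each of the compact sets $\M(\mu)$ is finite, and Theorem~\ref{thm:main} applies with $K_1=0$. \qed

\appendix

\section{The thermodynamic limit}\label{app}

\begin{prop}
The limit $p_\ell(\mu)$ exists, is finite, and is the same for cubes and for tori.
\end{prop}

\begin{proof}
By \eqref{super}, $0\leq\log\Xi_\Lambda\leq C|\Lambda|$, where constants may now depend on all parameters. Atoms in cubes at distance at least $1$ interact non-positively. Packing such cubes of side $a$ into a large cube or torus shows that the lower limit is at least
\[
\sup_a\frac{\log\Xi_{[0,a]^d}}{\beta(a+1)^d}.
\]
So the limit for cubes exists and equals this supremum, and it bounds the lower limit for tori from below.

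Now identify a torus $\T$ of side $a$ with a cube $\Lambda$. By \eqref{super} and Jensen's inequality, $\E\sum_uN_u^\kappa\leq Ca^d$ on the torus. By translation invariance, $\E N_u^2\leq C$. Let $Y$ be the sum of the negative parts of the torus interactions over two kinds of pairs: those with an atom within $n\ell$ of $\partial\Lambda$, and those whose torus distance differs from their Euclidean distance. Then $\E Y\leq Ca^{d-1}$.

The torus energy plus $Y$ is at least the Euclidean energy of the molecules that have no bond across $\partial\Lambda$. The other molecules have total a priori mass at most $Ca^{d-1}$. Hence
\[
\Xi_\T\,\e^{-\beta\E Y}\leq\Xi_\T\,\E\,\e^{-\beta Y}\leq\Xi_\Lambda\,\e^{Ca^{d-1}},
\]
which gives the matching upper bound.
\end{proof}

\end{document}
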